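\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remi}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\mb}{\mathbf}\newcommand{\mc}{\mathcal}\newcommand{\mr}{\mathrm}
\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\newcommand{\e}{\mathfrak e}\newcommand{\st}{\mathrm{st}}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Fl}{\mathrm{Fl}}
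\newcommand{\BL}{\mathrm{BL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ST}{\mathrm{ST}_{\mathrm{ell}}}\newcommand{\Sh}{\mathrm{Sh}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tam}{tam}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{On the Scholze--Shin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Scholze--Shin conjecture, as formulated by Youcis, for unramified local data of abelian type at an odd prime and for every endoscopic datum that occurs in the stabilized trace formula of a Shimura variety of abelian type. For unramified PEL data of type A or C we prove it for all endoscopic data. Thus the twisted endoscopic transfers of the local test functions $\phi_{\tau,h}$ are given by Fargues--Scholze operators on the endoscopic groups. The main step is a local-global compatibility theorem, with multiplicities, for the stable part of the cohomology of compact Shimura varieties at ramified primes. No case of the endoscopic classification of representations is used.
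\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\renewcommand{\thesubsection}{\arabic{subsection}}

Fix an odd prime $p$, a reductive group $\mc G$ over $\Z_p$ with generic fiber $G$, and a minuscule cocharacter $\mu$. Let $\tau$ be a Weil group element of degree $n\geqslant1$ which fixes the conjugacy class of $\mu$, and let $h$ be a locally constant function on $\mc G(\Z_p)$. These data determine a \emph{local test function}
\[
\phi_{\tau,h}\colon G(\Q_{p^n})\to\C,\qquad b\mapsto\tr\big(\tau\times h\mid H^*(\mc D_\infty(\mc G,b,\mu)_{\C_p},\ov\Q_\ell)\big),
\]
supported on the double coset attached to $\mu$. Here $\mc D_\infty(\mc G,b,\mu)$ is the level tower over the generic fiber of the deformation space of $b$. The construction is due to Scholze \cite{Sch13b} for EL and PEL data and to Youcis \cite{You} in general.

\head{The trace formula.} For a Shimura variety of abelian type, \cite{You} writes the trace of $\tau\times hf^p$ on cohomology as a sum over endoscopic data $\e=(H,\mc H,s,\eta)$. At $p$, the term for $\e$ involves a twisted transfer $f^\e_{\tau,h}$ of $\phi_{\tau,h}$ to $H$. To extract Galois representations or zeta functions from this formula, one needs the traces of $f^\e_{\tau,h}$ on representations of $H(\Q_p)$.

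\head{The Scholze--Shin conjecture.} Let $z^\e_{\mu,\tau}$ be the element of the Bernstein center of $H$ which Fargues--Scholze \cite{FS} attach to the following function on $L$-parameters:
\[
\lambda\mapsto p^{n\langle\rho_G,\mu\rangle}\tr\big(s\cdot\eta(\lambda(\tau))\mid r_\mu\big).
\]
The conjecture of \cite[Conjectures 7.1 and 7.2]{SS13}, in the form of \cite[\S5.3]{You}, is the identity
\begin{equation}\tag{SS}\label{SS}
f^\e_{\tau,h}=_\st z^\e_{\mu,\tau}*h^\e .
\end{equation}
Here $h^\e$ is an ordinary transfer of $h$, and $=_\st$ means equality of stable orbital integrals.

\head{The goal of this article.} We prove \eqref{SS} in all the cases that arise from Shimura varieties of abelian type. The hypotheses below are defined in \S\ref{ss:abelian}. Roughly, $\e$ is \emph{quadratic} if $s$ is an involution up to central elements and up to $Z(\wh H)^{\Gamma,\circ}$. The group $H$ may be ramified.

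\begin{thmi}[see Theorem \ref{thm:main} and Lemma \ref{lem:examples}]\label{thmi:main}
If $(G,\mu)$ is of abelian type and $\e$ is quadratic, then \eqref{SS} holds for all $\tau$ and $h$. In particular it holds:
\begin{enumerate}
\item for the principal endoscopic datum, whenever $(G,\mu)$ is of abelian type;
\item for the component at $p$ of every endoscopic datum contributing to the stabilized trace formula of a Shimura variety of abelian type unramified at $p$;
\item for all endoscopic data, if $(G,\mu)$ comes from unramified EL or PEL data of type A or C.
\end{enumerate}
\end{thmi}

\begin{remi}[What remains open]
The conjecture of \cite{You} also covers pairs $(G,\mu)$ that are not of abelian type, such as those of type $E_6$ or $E_7$, and non-quadratic $\e$. We prove nothing in those cases.
\end{remi}

\begin{remi}[Some previous work]\leavevmode
\begin{itemize}
\item For $h$ the unit element, \eqref{SS} is the twisted fundamental lemma. For general linear groups it is due to Scholze \cite{Sch13a} and Scholze--Shin \cite{SS13}. Chi--Haines \cite{CH} treat inner forms of these groups.
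\item The closely related test function conjecture of Haines--Kottwitz \cite{Hai} is known for parahoric local models; see \cite{HR}. Bertoloni Meli \cite{BM} obtains an analogous averaging formula for Rapoport--Zink spaces of PEL type from the expected properties of the local and global Langlands correspondences.
\item Daniels--van Hoften--Kim--Zhang \cite{DHKZ} construct Igusa stacks in abelian type. They deduce a weak compatibility between the cohomology of Shimura varieties and Fargues--Scholze parameters, and strengthen it under a multiplicity one hypothesis. We need the multiplicities in general.
\end{itemize}
\end{remi}

\subsection{Local-global compatibility}
Let $(\mb G,\mb X)$ be a compact Shimura datum of abelian type as in Setup \ref{setup:lg}, with $\mu=-\mu_h$. The group $\mb G_{\Q_p}$ is quasi-split, but may be ramified.

\begin{thmi}[see Theorem \ref{thm:lg}]\label{thmi:lg}
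Suppose that $f^p$ is stabilizing at an auxiliary prime. Then for every $\tau$ in the Weil group of the reflex field at $p$ and every $f_p$,
\[
\dim r_\mu\cdot\tr\big(\tau\times f_pf^p\mid H^*(\mb G,\mb X,\xi)\big)=\tr\big((z_{\mu,\tau}*f_p)f^p\mid H^*(\mb G,\mb X,\xi)\big).
\]
\end{thmi}

We test this identity on the elliptic parts of all Jacquet modules. There are two ingredients.

The first is local. We add the Weil group action to the stable part of the character formula of Hansen--Kaletha--Weinstein \cite{HKW}. Combining that formula with the spectral action is an idea of Fu \cite{Fu}, pursued in \cite{KV,Han}. Here a positive definite Euler form allows us to treat every parameter.

The second is global. We filter a Jacquet module by the Bruhat strata of the Hodge--Tate flag variety, much as Boxer--Pilloni \cite{BP} do for coherent cohomology. We compute the character of each graded piece by counting special points.

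\subsection{Passage to endoscopic groups}
We apply Theorem \ref{thmi:lg} to Shimura varieties attached to the endoscopic groups of $\mb G$. It shows that each term of Kottwitz's stabilized formula, as a function of Frobenius, extends continuously to the global Galois group, with known values at $p$. Chebotarev's theorem then gives the following.

\begin{thmi}[see Theorem \ref{thm:stf}]\label{thmi:stf}
Let $(\mb G,\mb X)$ be as in Setup \ref{setup:stf}, and let $f$ be supported on very regular elliptic elements at an auxiliary prime. With no condition on $\mb G$ or $f$ at $p$,
\[
\tr\big(\tau\times f\mid H^*(\mb G,\mb X,\xi)\big)=\sum_\e\iota(\mb G,\e)\,\ST^{\mb H}\big((z^\e_{\mu,\tau}*f^\e)f^\e_\xi\big).
\]
\end{thmi}

Theorem \ref{thmi:main} follows by comparing this with the formula of \cite{You}. As in \cite{Sch13a,SS13}, the local identity is thus proved globally. The difference is that no local Langlands correspondence other than that of Fargues--Scholze is needed.

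\subsection{Applications to Shimura varieties}
Theorem \ref{thmi:main} removes the test functions from the trace formula of \cite{You} in abelian type, with no compactness or auxiliary hypothesis (Corollary \ref{cor:formula}). For compact Shimura varieties of abelian type without endoscopy, the description in \cite[\S5.4]{You} of the cohomology and of the semisimple local zeta factors at bad level becomes unconditional (Corollary \ref{cor:zeta}).

\subsection*{Notation and Conventions}
\begin{itemize}
\item We fix a prime $\ell\ne p$, an isomorphism $\ov\Q_\ell\simeq\C$, and $\ov\Q\subset\C$. Absolute Galois groups are written $\Gamma$ or $\Gamma_F$.
\item For $\tau\in W_{\Q_v}$, the integer $n(\tau)$ is the power of geometric Frobenius induced by $\tau$. As in \cite{You}, class field theory is normalized geometrically, and $L$-parameters and transfer factors are normalized accordingly.
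\item Minuscule cocharacters may be central, and are taken up to conjugacy. We write $E_\mu$ for the field of definition, $d_\mu=\langle2\rho,\mu\rangle$, and $(r_\mu,V_\mu)$ for the usual representation of $\wh G\rtimes W_{E_\mu}$. A Shimura datum is labelled by $\mu=-\mu_h$.
\item Over $\Q_v$, and for $\tau\in W_{E_\mu}$, the element $z_{\mu,\tau}$ of the Bernstein center acts on a representation with Fargues--Scholze parameter $\varphi$ by $z_{\mu,\tau}(\varphi)=v^{n(\tau)d_\mu/2}\tr r_\mu(\varphi(\tau))$. It acts on adelic functions through their component at $v$.
\item Fargues--Scholze parameters are compatible with class field theory for tori, twists, central characters, products, maps inducing isomorphisms of adjoint groups, and parabolic induction \cite[Theorem I.9.6]{FS}. The resulting central elements preserve $=_\st$ \cite{Han}. We use these facts freely.
\item A function $f$ is \emph{unstable} if $f=_\st0$. It is \emph{cuspidal} if its regular non-elliptic orbital integrals vanish. It is \emph{stable cuspidal} if moreover its orbital integrals are constant on each strongly regular stable class.
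\item A semisimple element $\gamma$ is \emph{very regular} if its root values $\alpha(\gamma)$ are pairwise distinct. Such an element is strongly regular. The condition passes to endoscopic groups and to quotients.
\item An invariant distribution is \emph{admissible} if on each Bernstein component it is a finite linear combination of characters. We write $r_P$ for the normalized Jacquet functor.
\item $H^*(\mb G,\mb X,\xi)$ is the alternating sum of the compactly supported $\ell$-adic cohomology groups of the Shimura tower, with coefficients given by an algebraic representation $\xi$.
\end{itemize}

\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

\section{Abelian-type data and the stabilized trace formula}

In this section we define the hypotheses of Theorem \ref{thmi:main} and state the facts about $\phi_{\tau,h}$ that we take from the literature.

\subsection{Abelian type and quadratic endoscopic data}\label{ss:abelian}

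\begin{defn}\label{def:Deligne}
Let $G$ be a connected reductive group over a field of characteristic $0$. A Galois-stable set $\Omega$ of minuscule cocharacters satisfies \emph{Deligne's condition} if the following holds. Every geometric simple factor of $G^{\mr{ad}}$ has type A, B, C or D. On the factors of type $D_m$ with $m\geqslant4$, one can choose, Galois-equivariantly, a vector representation with weights $\pm e_1,\dots,\pm e_m$ and one of two labels, so that:
\begin{itemize}
\item[$(\R)$] on a factor with this label, each member of $\Omega$ is $0$ or is conjugate to $(1,0,\dots,0)$;
\item[$(\mathbb H)$] on a factor with this label, each member of $\Omega$ is $0$ or $(\pm\frac12,\dots,\pm\frac12)$, and all characters of a maximal torus of $G$ have integral coordinates.
\end{itemize}
We then let $G^\flat\to G^{\mr{der}}$ be the central cover which is $\SO_{2m}$ on the factors labelled $\mathbb H$ and simply connected on the others.
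\end{defn}

A Shimura datum is of abelian type exactly when the Galois orbit of $\mu$ satisfies this condition \cite[\S2.3]{Del}.

\begin{defn}\label{def:abelian}
A pair $(G,\mu)$ over $\Q_p$ is \emph{of abelian type} if $\mu$ lies in a finite set $\Omega$ which satisfies Deligne's condition and which has a nontrivial member on each geometric simple factor of $G^{\mr{ad}}$. Fix such an $\Omega$ and the labels. An endoscopic datum $\e$ is \emph{quadratic} if some element of $s\cdot Z(\wh H)^{\Gamma,\circ}$ has image of order at most $2$ in $\wh{G^\flat}$.
\end{defn}

The center of $\wh{G^\flat}$ is killed by $2$, so this condition depends only on $s$ modulo $Z(\wh G)$. For a Shimura datum $(\mb G,\mb X)$, call a global endoscopic datum \emph{relevant} if the elliptic maximal tori of $\mb G_\R$ come from $\mb H_\R$.

\begin{lem}\label{lem:examples}\leavevmode
\begin{enumerate}
\item If $(\mb G,\mb X)$ is of abelian type, then so is $(\mb G_{\Q_p},\mu)$, and every relevant endoscopic datum is quadratic at $p$.
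\item A pair coming from unramified EL or PEL data of type A or C is of abelian type, and all of its endoscopic data are quadratic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take for $\Omega$ the global Galois orbit of $\mu$. Modulo $Z(\wh G)$, the element $s$ is a $\Gamma_\R$-invariant element of the dual of an elliptic real torus. Complex conjugation acts by inversion on the image of this dual torus in $\wh{G^\flat}$.

(2) The group $G$ contains a product $G_0$ of Weil restrictions of general linear, unitary and symplectic groups, with $G_0^{\mr{der}}=G^{\mr{der}}$. The first two kinds have noncentral minuscule cocharacters, and $\mu$ is nontrivial on the third. So $(G,\mu)$ is of abelian type.

We may take $s$ to be $\Gamma$-invariant. Let $s_0$ and $\wh H_0$ be the images of $s$ and $\wh H$ in $\wh G_0$. The group $\mc H$ permutes the standard representations of $\wh G_0$ and their duals, and commutes with $s_0$. Hence the elements $\psi(s_0)$, for functions $\psi\colon\C^\times\to\C^\times$ with $\psi(x^{-1})=\psi(x)^{-1}$ and $\psi(\pm1)=1$, form a subtorus of $Z(\wh H_0)^\Gamma$. This subtorus lies in the image of $Z(\wh H)^{\Gamma,\circ}$. If $\psi(x)=x$ for $x\ne-1$, then $s_0\psi(s_0)^{-1}$ has square $1$.
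\end{proof}

\subsection{Transfers}\label{ss:transfers}
Let $G$ be unramified, $n=n(\tau)\geqslant1$, and $s\in Z(\wh H)^\Gamma$. Suppose that $\gamma_H$ matches a strongly regular $\gamma\in G(\Q_p)$ with centralizer $T$. The twisted transfer is characterized by
\begin{equation}\label{eq:transfer}
\SO_{\gamma_H}(f^\e_{\tau,h})=\Delta(\gamma_H,\gamma)\sum_\delta\langle\beta(\gamma,\delta),s\rangle\,\mr{TO}_\delta(\phi_{\tau,h});
\end{equation}
see \cite[\S5.1]{You}. Here $\delta$ runs over the twisted conjugacy classes with norm $\gamma$. The invariant $\beta(\gamma,\delta)$ lies in $B(T)=X^*(\wh T^\Gamma)$, and $n$ times its Newton point is the valuation of $\gamma$. Multiplying $s$ by $z\in Z(\wh G)$ multiplies both sides of \eqref{SS} by $\mu(z)$.

In general the functions in \eqref{SS} live on an auxiliary central extension of $H$. Changing the auxiliary data changes both sides by the same pullback and character twist. So we may use any auxiliary data. In particular, when there is an $L$-embedding $\eta\colon{}^LH\to{}^LG$, we may use $H$ itself with any such $\eta$. The same applies to the global formulas below.

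\begin{thm}[{Twisted fundamental lemma; \cite[\S7]{Kot90}, \cite{LMW}, \cite[\S7.4]{KSZ}}]\label{thm:FL}
Let $h=1_{\mc G(\Z_p)}$, so that $\phi_{\tau,h}$ is the characteristic function of the double coset of $\mu$. Then \eqref{SS} holds. Both sides are unstable if $H$ is ramified.
\end{thm}

\subsection{The Langlands--Kottwitz--Scholze formula}

\begin{thm}[{\cite[\S\S4.3--4.4]{You}, extending \cite{KSZ}}]\label{thm:LKS}
Let $(\mb G,\mb X)$ be of abelian type with $\mb G=\mb G^c$, i.e.\ the center has the same split rank over $\Q$ and $\R$. Let $v\ne\ell$ be an odd prime at which $\mb G$ has a reductive model $\mc G$. Let $h$ be a function on $\mc G(\Z_v)$, and let $\tau$ lie in the Weil group of $E_\mu$ at a place over $v$. Suppose that $n(\tau)$ is large in terms of $f^v$; if $\mb G^{\mr{ad}}$ is anisotropic, it is enough that $n(\tau)\geqslant1$. Then
\[
\tr\big(\tau\times hf^v\mid H^*(\mb G,\mb X,\xi)\big)=\sum_\e\iota(\mb G,\e)\,\ST^{\mb H}\big(f^\e_{\tau,h}\,f^{v,\e}f_\xi^\e\big).
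\]
The sum is over relevant elliptic endoscopic data, $\iota(\mb G,\e)>0$, and $f^\e_\xi$ is Kottwitz's archimedean function.
\end{thm}

\begin{nota}\label{nota:S}
Let $\mb H$ be a reductive $\Q$-group such that $\mb H_\R$ has an anisotropic maximal torus, and let $w\ne p,\ell$ be a prime. A function $f=f_wf^w$ on $\mb H(\A_f)$ is \emph{$w$-regular} if $f_w$ is supported on very regular elliptic elements. For such $f$ we put
\[
S_\xi(f)=\tam(\mb H)\sum_\gamma\vol(T_\gamma(\R))^{-1}\tr\xi(\gamma)\,\SO_\gamma(f).
\]
Here $\tam$ is the Tamagawa number, and $\gamma$ runs over the very regular $\R$-elliptic stable classes of the quasi-split inner form. Its centralizer $T_\gamma$ carries the Tamagawa measure. The sum is finite.
\end{nota}

\begin{rem}\label{rem:infty}
Suppose that $\mb G_\R$ has an anisotropic maximal torus, and that $\e$ is relevant and has an $L$-embedding. By \cite[\S7]{Kot90}, $f^\e_\xi$ is a linear combination of pseudo-coefficients of stable discrete series characters, and the following hold.
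\begin{enumerate}
\item On $w$-regular functions, $g\mapsto\ST^{\mb H}(gf^\e_\xi)$ is a linear combination of the distributions $S_{\xi'}$ for $\mb H$. For the principal datum it equals $S_\xi$.
\item If $\xi$ is trivial, then $\SO_\gamma(f^\e_\xi)\ne0$ for every elliptic $\mb G$-regular $\gamma\in\mb H(\R)$.
\end{enumerate}
\end{rem}

\section{Hecke operators and stable elliptic characters}

In this section we compute the Weil group action on Hecke operators, as seen by stable elliptic characters. We then give a criterion for a stable distribution to vanish.

\begin{nota}\label{nota:local}
Let $G$ be any connected reductive group over $F=\Q_p$.
\begin{itemize}
\item Sheaves on $\Bun_G$ are objects of $D_{\mr{lis}}(\Bun_G,\ov\Q_\ell)$. We write $i_b$ for the inclusions of the strata and $T_V$ for the Hecke operators \cite{FS}.
\item For minuscule $\mu$, let $\Fl_\mu$ be the flag variety of modifications of type $\mu$ of the trivial bundle, and let $\BL\colon[\Fl_\mu/G(F)]\to\Bun_G$ be the Beauville--Laszlo map.
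\item The fixed points of a maximal torus on $\Fl_\mu$ are the points $x_\lambda$, for $\lambda$ in the Weyl orbit of $\mu$. The stabilizer of $x_\lambda$ has roots $\{\alpha:\langle\alpha,\lambda\rangle\leqslant0\}$.
\item The image of $\BL$ contains one basic class $b_\mu$. It depends only on the image of $\mu$ in $\pi_1(G)_\Gamma$.
\item For a sheaf $A$ we have the complex of $G(F)\times W_{E_\mu}$-representations
\[
R_\mu(A)=R\Gamma(\Fl_{\mu,\C_p},\BL^*A)=i_1^*T_{V_\mu}A\,[-d_\mu](-d_\mu/2).
\]
\item For $b$ basic and $\Theta$ a virtual character of $G_b(F)$, let $\Theta^\st$ be the average of $\Theta$ over the conjugacy classes in each elliptic strongly regular stable class. These stable classes are the same for all basic $b$.
\end{itemize}
\end{nota}

Let $\mc C$ be the category of sheaves that are both compact and ULA. It is generated by the $i_{b!}\pi$ with $\pi$ irreducible. It is the direct sum, over semisimple parameters $\varphi$, of subcategories $\mc C_\varphi$ whose objects are killed by a power of the maximal ideal of $\varphi$. Hecke operators preserve each $\mc C_\varphi$; see \cite[\S\S VII.7, IX.2, IX.5]{FS}.

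\begin{prop}\label{prop:local}
Let $A\in\mc C_\varphi$ and $\tau\in W_{E_\mu}$. Let $\Theta_\tau$ be the virtual character $\tr(\tau\times-\mid R_\mu(A))$, and let $\Theta$ be the character of $i_{b_\mu}^*A$. Then $\Theta_\tau^\st=z_{\mu,\tau}(\varphi)\,\Theta^\st$.
\end{prop}

\subsection{An Euler form}
We write $V=V_\mu$ and $K=K_0(\mc C_\varphi)\otimes\C$.

\begin{constr}\label{constr:eigen}
Let $\mathfrak X$ be the connected component of the stack of $L$-parameters containing $\varphi$. Let $\mc O$ be its ring of functions and $\wh{\mc O}$ the completion at $\varphi$. Vector bundles on $\mathfrak X$ act on $\mc C_\varphi$, and the bundle $V$ acts as $T_V$, compatibly with the Weil group \cite[\S X.1]{FS}. Modules of homomorphisms between vector bundles are finite over $\mc O$. So the action extends to direct summands of base changes to $\wh{\mc O}$.

Over $\wh{\mc O}$, Hensel's lemma factors the characteristic polynomial of $\tau$ on $V$. This gives $V=\bigoplus_cV_c$, where $c$ runs over the eigenvalues of $r_\mu(\varphi(\tau))$, and the rank of $V_c$ is the multiplicity $m_c$ of $c$. The bundle $V_c$ acts as the generalized $c$-eigenspace of $\tau$ on $T_V$. We obtain commuting operators $[\wedge^kV_c]$ and $[\wedge^kV_c^\vee]$ on $K$.
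\end{constr}

\begin{lem}\label{lem:Euler}
There is a positive semidefinite Hermitian form on $K$ for which $[\wedge^kV_c]$ and $[\wedge^kV_c^\vee]$ are adjoint. Its radical consists of the classes whose characters vanish on the elliptic regular elements of every basic stratum.
\end{lem}

\begin{proof}
Let $S$ be the maximal split quotient torus of $G$, and put $L=X_*(S)$. The valuation $S(F)\to L$ makes $\ov\Q_\ell[L]$ a local system on $\Bun_S$. Let $\mc L$ be its pullback to $\Bun_G$. For $\pi$ irreducible, $\pi\otimes\ov\Q_\ell[L]$ is finitely generated, so $A\otimes\mc L$ is compact for $A\in\mc C_\varphi$. For $A,B\in\mc C_\varphi$, the complex $R\mr{Hom}(A\otimes\mc L,B)$ is therefore perfect. Define $\langle A,B\rangle$ to be the Euler characteristic of the summand on which $L$ acts unipotently.

Let $A=i_{b!}\pi$. If $b$ is not basic, then $G_b$ has a larger split center than $G$, so there is a homomorphism $G_b(F)\to L\times\Z$ with image of finite index. Then $A\otimes\mc L$ is the cone of an $L$-linear endomorphism of the compact object $i_{b!}(\pi\otimes\ov\Q_\ell[L\times\Z])$. Hence $\langle A,B\rangle=0$.

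If $b$ is basic, then $i_b$ is open. All constituents $\rho$ of $i_b^*B$ have the same central character as $\pi$. Such a $\rho$ contributes $\sum_i(-1)^i\dim\mr{Ext}^i(\pi,\rho)$, with extensions taken among representations having this character on the split center. By \cite[\S III.4]{SchSt}, this number is the elliptic pairing of the characters of $\pi$ and $\rho$. After a twist that makes the central character unitary, that pairing is the $L^2$ inner product on elliptic conjugacy classes. This proves positivity and identifies the radical.

The two pullbacks of $\mc L$ to the Hecke stack of $\mu$ differ by an unramified character $W_{E_\mu}\to L$. By the projection formula,
\[
T_{V^{\otimes k}}(A\otimes\mc L)\simeq T_{V^{\otimes k}}(A)\otimes\mc L .
\]
This isomorphism respects $L$ and the symmetric group, and multiplies each of the $k$ actions of $\tau$ by an element of $L$. On summands where $L$ is unipotent, this multiplication does not change generalized eigenspaces. The adjunction between $T_{V^{\otimes k}}$ and $T_{V^{\vee\otimes k}}$ now gives the adjointness.
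\end{proof}

\subsection{The Weil group action}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\ov K$ be the quotient of $K$ by the radical. Operators that have adjoints preserve the radical. So the operators of Construction \ref{constr:eigen} act on $\ov K$. So does $[W]=[T_W]$ for every representation $W$ of $\wh G$, by the same argument.

Let $T\subset G$ be an elliptic maximal torus and $\gamma\in T(F)$ strongly regular. A class $\beta\in B(T)=X_*(T)_\Gamma$ has basic image $b$ and gives an embedding $T\subset G_b$. Let $\theta_A(\gamma,\beta)$ be $(-1)^{\langle2\rho,\beta\rangle}$ times the character of $i_b^*A$ at $\gamma$. As $\beta$ runs over the fiber above $b$, the element $\gamma$ runs over the conjugacy classes in a stable class of $G_b(F)$. The formula of \cite[Theorem 6.5.2]{HKW}, applied to each $G_b$, says that
\begin{equation}\label{eq:HKW}
\theta_{T_WA}(\gamma,\beta)=\sum_{\lambda\in X_*(T)}\dim W_\lambda\cdot\theta_A(\gamma,\beta+\lambda).
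\end{equation}
It is stated there for $*$-extensions from basic strata. Verdier duality gives it for $!$-extensions, and these span $\ov K$.

The fibers of $B(T)\to B(G)$ are torsors under a finite abelian group generated by the coroots. By \eqref{eq:HKW}, the operator $[\wh{\mathfrak g}]$ is diagonalizable on $\ov K$. Its eigenvalues are among the finitely many numbers $\tr(\kappa\mid\wh{\mathfrak g})$, with $\kappa$ a character of one of these groups. The value $\dim\wh{\mathfrak g}$ occurs only for $\kappa=1$. So the projection to the corresponding eigenspace $\ov K^\st$ is the operation $\Theta\mapsto\Theta^\st$ on each basic stratum. It commutes with all our operators.

Put $D=\dim V$ and $u=[V]/D$. On $\ov K^\st$, formula \eqref{eq:HKW} shows that $u$ is the shift of $\beta$ by $\mu$, that $[V^\vee]/D$ is its inverse, and that $[\wedge^kV]=\binom Dku^k$. Hence
\begin{equation}\label{eq:lambda}
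\prod_c\Big(\sum_{k=0}^{m_c}[\wedge^kV_c]\,t^k\Big)=(1+ut)^D .
\end{equation}
Let $\mc A\subset\mr{End}(\ov K^\st)$ be the algebra generated by the operators of Construction \ref{constr:eigen}. It is commutative, and it is closed under adjoints for a positive definite form. So it is reduced.

Modulo any prime ideal of $\mc A$, unique factorization shows that the factor indexed by $c$ in \eqref{eq:lambda} is $(1+ut)^{k_c}$, with $k_c\leqslant m_c$. Since $\sum k_c=D=\sum m_c$, we have $k_c=m_c$. As $\mc A$ is reduced, $[V_c]=m_cu$. Therefore
\[
\sum_cc\,[V_c]=\tr r_\mu(\varphi(\tau))\cdot u\qquad\text{on }\ov K^\st .
\]
Apply this to the projection of $A$ and restrict to the trivial stratum. The shift by $d_\mu$ cancels the sign in $\theta_A$, and the Tate twist supplies the factor $p^{n(\tau)d_\mu/2}$.
\end{proof}

\begin{cor}\label{cor:local}
Let $A$ be a ULA sheaf with an endomorphism $y$. Let $\mu$ and $\mu'$ be minuscule with the same image in $\pi_1(G)_\Gamma$. For $\tau\in W_{E_\mu}$ and $f$ stable cuspidal,
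\[
\dim V_{\mu'}\cdot\tr\big(\tau\times y\times f\mid R_\mu(A)\big)=\tr\big(y\times(z_{\mu,\tau}*f)\mid R_{\mu'}(A)\big).
\]
The same holds for a compatible system of ULA sheaves with $\ell$-power torsion coefficients, with traces taken in the limit.
\end{cor}

\begin{proof}
Filter $A$ by the finitely many strata in the images of the two Beauville--Laszlo maps. At the level of $f$, the stratum $b$ contributes the derived tensor product over $G_b(F)$ of the admissible complex $i_b^*A$ with the compactly supported cohomology of a local Shimura variety, up to a twist. The latter complex is compact, already over $\Z_\ell$ \cite[Theorem IX.3.1]{FS}. So the tensor product commutes with the $\ell$-adic limit, and only finitely many Bernstein components of $i_b^*A$ contribute.

We may thus replace $(A,y)$ by a finite linear combination of objects $i_{b!}\pi$, with $y=1$. The value of a character on $f$ depends only on its stable average. Now apply Proposition \ref{prop:local} to $(\mu,\tau)$ and to $(\mu',1)$.
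\end{proof}

\subsection{A vanishing criterion}

\begin{lem}\label{lem:vanish}
Let $\Theta$ be a stable admissible distribution on $G(F)$. Suppose that $r_P\Theta$ kills the stable cuspidal functions on $M(F)$ for each standard parabolic $P=MN$, including $G$. Then $\Theta=0$.
\end{lem}

\begin{proof}
We first show that $r_P\Theta$ is stable. Let $g$ be an unstable function on $M(F)$. Let $g_k$ be its translate by $t^k$, where $t$ is central in $M$ and strictly contracts $N$. For $k\gg0$, Jacquet's lemma gives a function $f_k$ with $\tr\pi(f_k)=\tr(r_P\pi)(g_k)$ for all irreducible $\pi$. By \cite{Cas}, the normalized orbital integrals of $f_k$ agree with those of $g_k$ at contracting elements of $M(F)$, and vanish on all other regular classes. So $f_k$ is unstable, and $r_P\Theta(g_k)=0$ for $k\gg0$. This quantity is a finite sum of exponentials in $k$, so it also vanishes for $k=0$.

Every cuspidal function is the sum of a stable cuspidal function and an unstable one \cite[Proposition 3.5]{Art}. Thus $r_P\Theta$ kills all cuspidal functions. These are preserved by the Bernstein center, so we may assume that $\Theta$ lies in one Bernstein component. Each $r_P\Theta$ is then a linear combination of properly induced characters \cite{Kaz}. Such a combination is zero if all of its proper Jacquet modules vanish \cite[\S5]{BDK}. By induction on $M$, every $r_P\Theta$ vanishes.
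\end{proof}

\section{Local-global compatibility}

In this section we prove Theorem \ref{thmi:lg}.

\begin{setup}\label{setup:lg}
We fix the following:
\begin{itemize}
\item a Shimura datum $(\mb G,\mb X)$ of abelian type such that $\mb G^{\mr{ad}}$ is anisotropic, $\mb G_\R$ has an anisotropic maximal torus, and $G=\mb G_{\Q_p}$ is quasi-split;
\item a place of $\ov\Q$ over $p$, with Weil group $W_p\subset\Gamma_{E_\mu}$;
\item a $w$-regular function $f^p$ whose component $f_w$ is stable cuspidal; following Labesse \cite{Lab}, we call such a function \emph{stabilizing};
\item an algebraic representation $\xi$, and a neat level $K^p$ for $f^p$.
\end{itemize}
We put $D=\dim V_\mu$. For $\sigma\in\Gamma_{E_\mu}$ we define an admissible distribution on $G(\Q_p)$ by
\[
\Theta_\sigma(f_p)=\tr\big(\sigma\times f_pf^p\mid H^*(\mb G,\mb X,\xi)\big).
\]
\end{setup}

\begin{thm}\label{thm:lg}
For all $\tau\in W_p$ and all $f_p$,
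\[
\Theta_\tau(f_p)=D^{-1}\,\Theta_1(z_{\mu,\tau}*f_p)=S_\xi\big((z_{\mu,\tau}*f_p)f^p\big).
\]
\end{thm}

\subsection{Fixed points and good primes}
Put $f=f_pf^p$. A fixed point of a Hecke correspondence in the support of $f$ is a point $[x,g]$ together with $\gamma\in\mb G(\Q)$, where $\gamma x=x$ and $g^{-1}\gamma g$ lies in that support. Then $\gamma$ is very regular. So the fixed point is transversal, and it is a special point for $T_\gamma$. Its \emph{type} is the stable class of the pair $(\gamma,\lambda)$, where $\lambda=-\mu_x\in X_*(T_\gamma)$. Each stable class $\gamma$ carries $D$ possible types.

\begin{lem}\label{lem:fixed}
The fixed points of type $(\gamma,\lambda)$ contribute to the Lefschetz number of $f$ exactly the term of $S_\xi(f)$ indexed by $\gamma$, whatever $\lambda$ is. In particular $\Theta_1(f_p)=D\cdot S_\xi(f)$.
\end{lem}

\begin{proof}
Write $T=T_\gamma$. The pairs $(\gamma',x)\in\mb G(\R)\times\mb X$ of type $(\gamma,\lambda)$ form exactly one $\mb G(\R)$-orbit. Indeed, the stabilizer of $x$ is compact, so its maximal tori are conjugate and its Weyl group is real. The contribution is therefore
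\[
\tr\xi(\gamma)\,\frac{\tam(T)}{\vol(T(\R))}\sum_{\gamma'}\mr O_{\gamma'}(f),
\]
where $\gamma'$ runs over the rational classes in the stable class which lie in one prescribed real class.

By pre-stabilization \cite[\S9]{Kot86}, $\tam(T)$ times this sum equals $\tam(\mb G)$ times a sum, over $\kappa\in\mathfrak K(T/\Q)$, of $\kappa$-weighted sums over adelic classes. Since $T$ is elliptic at $w$, a nontrivial $\kappa$ remains nontrivial at $w$. Its term vanishes because $f_w$ is stable cuspidal. The term $\kappa=1$ is $\SO_\gamma(f)$.
\end{proof}

\begin{lem}\label{lem:good}
For almost all primes $v$, and all $\sigma\in\Gamma_{E_\mu}$ of positive degree in a Weil group at $v$, we have $\Theta_\sigma(f_p)=S_\xi(z_{\mu,\sigma}*f)$. Moreover, $\Theta_\sigma$ is stable for every $\sigma\in\Gamma_{E_\mu}$.
\end{lem}

\begin{proof}
The transfers of $f_w$ to non-principal endoscopic data are unstable. So the first claim follows from Theorem \ref{thm:LKS}, Theorem \ref{thm:FL} and Remark \ref{rem:infty}. If $f_p$ is unstable, the continuous function $\sigma\mapsto\Theta_\sigma(f_p)$ therefore vanishes at Frobenius elements. These are dense.
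\end{proof}

\subsection{The Bruhat filtration of a Jacquet module}

\begin{nota}\label{nota:Igusa}
Choose a lattice in $\xi$ stable under $K^p$, and scale $f^p$ so that it acts integrally. In this subsection sheaves are compatible systems modulo the powers of $\ell$. Let $\mc L_\xi$ be the automorphic local system. Put $\Fl=\Fl_\mu$ and $\mc P=R\pi_{\mr{HT}*}\mc L_\xi$, where $\pi_{\mr{HT}}\colon\Sh_{K^p}\to\Fl$ is the Hodge--Tate period map.

By \cite[\S\S1.2, 1.4]{DHKZ}, $\pi_{\mr{HT}}$ is the base change along $\BL$ of a map from the Igusa stack to $\Bun_G$, compatibly with Hecke operators and Weil descent. Hence $\mc P=\BL^*\mc F$ for a sheaf $\mc F$ on $\Bun_G$ on which $f^p$ acts. We take $\mc F$ to be zero outside the open image of $\BL$. The sheaf $\mc P$ on $[\Fl/K_p]$ is ULA, being a proper pushforward from the smooth space $\Sh_{K_pK^p}$. As $\BL$ is smooth, $\mc F$ is ULA.
\end{nota}

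\begin{constr}\label{constr:Bruhat}
Let $P=MN$ be a standard parabolic subgroup of $G$. Its orbits on $\Fl$ are the $\Fl^\nu=P\cdot x_\nu$, where $\nu$ runs over the $M$-conjugacy classes of cocharacters conjugate to $\mu$.

Choose a cocharacter $\zeta$ of the split center of $M$ with positive weights on $N$. Embed $\Fl$ in $\mathbb P(\wedge^{d_\mu}\mathfrak g)$ by sending a parabolic subalgebra to its nilradical. The weight of $\zeta$ on the line $x_\nu$ is
\[
a(\nu)=-\tfrac12\sum_\alpha\langle\alpha,\zeta\rangle\langle\alpha,\nu\rangle .
\]
We choose $\zeta$ generic, so that $a(\nu)=a(\nu')$ forces $\nu-\nu'$ to be torsion in $\pi_1(M)_\Gamma$. The kernel of $\pi_1(M)_\Gamma\to\pi_1(G)_\Gamma$ is torsion-free. So $\nu$ and $\nu'$ then have the same image in $\pi_1(M)_\Gamma$.

For an integer $a$, decompose vectors as $x=x_{\leqslant a}+x_{>a}$ according to the weights of $\zeta$. The locus $\Fl_{\leqslant a}=\{x_{\leqslant a}\ne0\}$ is open and $P$-stable. The difference $\Fl_a=\Fl_{\leqslant a}\setminus\Fl_{\leqslant a-1}$ is the disjoint union of the $\Fl^\nu$ with $a(\nu)=a$. Put $D_a=\sum_{a(\nu)=a}\dim V_\nu$, where $V_\nu$ is the representation of $\wh M$.

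For a locally closed union $Y$ of orbits, define the complex of $M(\Q_p)$-representations
\[
J(Y)=\delta_P^{-1/2}\otimes R\Gamma_c(Y_{\C_p},\mc P)_{N(\Q_p)} .
\]
Then $J(\Fl)$ is the normalized Jacquet module of $R\Gamma(\Sh_{K^p},\mc L_\xi)$. It has a $W_p$-equivariant filtration with graded pieces $J(\Fl_a)$.
\end{constr}

The next result is the minuscule case of the compatibility of constant terms with Hecke operators, which is announced in general in \cite[\S1.4]{HHS}. Let $e_\nu^\pm$ be the number of roots $\alpha$ of $N$ with $\langle\alpha,\nu\rangle=\pm1$. Then $d_\mu=d_\nu+e_\nu^++e_\nu^-$.

\begin{prop}\label{prop:CT}
There is a ULA sheaf $A$ on $\Bun_M$, with an action of $f^p$, such that for every $\nu$ there is an isomorphism
\[
J(\Fl^\nu)\simeq\delta_P^{1/2}\otimes R_\nu(A)(-e_\nu^-)[-2e_\nu^-],
\]
equivariant for $M(\Q_p)$, $W_{E_\nu}$ and $f^p$.
\end{prop}

\begin{proof}
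Let $\mathfrak p\colon\Bun_P\to\Bun_G$ and $\mathfrak q\colon\Bun_P\to\Bun_M$ be the natural maps, and put $A=\mathfrak q_!\mathfrak p^*\mc F$. The functor $\mathfrak q_!\mathfrak p^*$ preserves ULA sheaves \cite[Theorem 1.2.1]{HHS}.

A $P$-bundle on the Fargues--Fontaine curve is geometrically trivial exactly when its $M$-bundle is, because $H^1(\mc O)=0$. So $[\Fl^\nu/P(\Q_p)]$ classifies modifications $\mc E\dashrightarrow\mc E'$ of $P$-bundles of type $\nu$ for which the $M$-bundle of $\mc E$ is geometrically trivial. Write $\Fl^M_\nu$ for the flag variety of $(M,\nu)$. Remembering only $\mc E'$ and the modification of $M$-bundles gives a map
\[
[\Fl^\nu/P(\Q_p)]\to[\Fl_\nu^M/M(\Q_p)]\times_{\Bun_M}\Bun_P .
\]
For fixed $\mc E'$, the possible $\mc E$ form the $P$-orbit of $x_{-\nu}$ in $\Fl_{-\mu}$. This orbit is a bundle of affine spaces of dimension $e_\nu^-$ over the $M$-orbit. So the displayed map is a bundle of affine spaces of that dimension.

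By base change, the $!$-pushforward of $\BL^*\mc F$ to $[\Fl^M_\nu/M(\Q_p)]$ is $\BL^*A(-e^-_\nu)[-2e^-_\nu]$. Now push forward to $[*/M(\Q_p)]$. The $!$-pushforward from $[*/P(\Q_p)]$ is $\pi\mapsto\delta_P^{-1}\otimes\pi_{N(\Q_p)}$, and the claim follows.
\end{proof}

In particular each $J(Y)$ is admissible. To compute its character we use a Lefschetz formula in the style of \cite{Fuj,Mie}.

\begin{lem}\label{lem:Lefschetz}
Let $X$ be a smooth projective variety over a $p$-adic field, and $\mc L$ a local system on $X$ with finite coefficients of order prime to $p$. Let $c_1,c_2\colon Z\to X$ be finite \'etale maps with transversal fixed points, and let $u\colon c_1^*\mc L\to c_2^*\mc L$ be a morphism. Let $U$ and $U'$ be quasi-compact open subsets of the adic space of $X$, with $\ov U\subset U'$ and $c_2(c_1^{-1}U')\subset U$. Then the trace of $u$ on $R\Gamma_c(U_{\C_p},\mc L)$ is the sum of its traces on the stalks at the fixed points lying over $U$.
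\end{lem}

\begin{proof}
The adic space is the limit of the special fibers of the projective flat models of $X$. By compactness there is a model in which $U$ and $U'$ are the tubes over open subsets $U_0$ and $U_0'$, with $\ov{U_0}\subset U_0'$. Extend $c_1$ and $c_2$ to a proper flat model of $Z$. Specialization is surjective, so $c_2(c_1^{-1}U_0')\subset U_0$.

Let $j$ be the inclusion of $U_0$. Then $u$ induces a cohomological correspondence on $j_!j^*R\Psi\mc L$, and the cohomology of this sheaf is $R\Gamma_c(U_{\C_p},\mc L)$ \cite[\S5.7]{Hub}. Every fixed point over $\ov{U_0}$ lies over $U_0$. By the Lefschetz--Verdier formula, the trace is the sum of the local terms of $R\Psi u$ at the components of the fixed locus over $U_0$. Local terms commute with specialization \cite[Proposition 1.3.5]{Var}. So the trace is the sum of the local terms of $u$ at the fixed points over $U$. By transversality these are the traces on stalks.
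\end{proof}

\begin{prop}\label{prop:equi}
For every locally constant compactly supported function $g$ on $M(\Q_p)$ and every $a$,
\[
D\cdot\tr\big(gf^p\mid J(\Fl_a)\big)=D_a\cdot\tr\big(gf^p\mid J(\Fl)\big).
\]
\end{prop}

\begin{proof}
It suffices to prove the same identity for $\Fl_{\leqslant a}$ and $D_{\leqslant a}=\sum_{a'\leqslant a}D_{a'}$. We may assume that $P\ne G$. Fix a lattice in $\wedge^{d_\mu}\mathfrak g$ graded by $\zeta$, with norm $\|\cdot\|$. Let $K_p=\ov N_0M_0N_0$ be a small pro-$p$ subgroup with an Iwahori factorization, acting trivially on the lattice modulo $p$. We may take $g=1_{M_0m_0M_0}$. Put $t=\zeta(p)$ and $m=m_0t^k$, with $k\gg0$.

\head{Step 1: an open subspace.} Consider the $K_p$-stable quasi-compact open subsets
\[
Y=\{\|x_{>a}\|\leqslant\|x_{\leqslant a}\|\},\qquad Y'=\{\|px_{>a}\|\leqslant\|x_{\leqslant a}\|\}
\]
of $\Fl$. We have $\ov Y\subset Y'$ and $mY'\subset Y$. The sets $t^{-i}Y$ increase and exhaust $\Fl_{\leqslant a}$. Put $U=\pi_{\mr{HT}}^{-1}(Y)/K_p$. By Lemma \ref{lem:Lefschetz}, the trace of $1_{K_pmK_p}f^p$ on $R\Gamma_c(U,\mc L_\xi)=R\Gamma_c(Y,\mc P)^{K_p}$ is the contribution of the fixed points lying in $U$.

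\head{Step 2: the fixed points in $U$.} Every element of $K_pmK_p$ is $K_p$-conjugate into $M_0mM_0$, since $m$ is strongly contracting. So a fixed point $[x,g']$ of type $(\gamma,\lambda)$ can be represented so that $\gamma'=g_p'^{-1}\gamma g'_p$ lies in $M_0mM_0$. The centralizer $T'$ of $\gamma'$ then contains $\zeta$. By functoriality of $\pi_{\mr{HT}}$ for the torus $T_\gamma$, the period of the point is the $T'$-fixed point $x_{\lambda'}$, where $\lambda'=g_p'^{-1}\lambda g'_p$. It lies in $Y$ if and only if $a(\lambda')\leqslant a$.

The pair $(P,M)$ is determined by the valuations of the root values of $\gamma'$, and $\zeta$ is central in $M$. So the cocharacter $g'_p\zeta g_p'^{-1}$ of $T_\gamma$ depends only on the stable class of $\gamma$. Membership in $U$ thus depends only on the type, and for each $\gamma$ it holds for exactly $D_{\leqslant a}$ types. Lemma \ref{lem:fixed} gives
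\begin{equation}\label{eq:equi}
D\cdot\tr\big(1_{K_pmK_p}f^p\mid R\Gamma_c(Y,\mc P)\big)=D_{\leqslant a}\cdot\tr\big(1_{K_pmK_p}f^p\mid R\Gamma(\Fl,\mc P)\big).
\end{equation}

\head{Step 3: passage to Jacquet modules.} Work modulo $\ell^r$. Let $U_t$ be the action of $t$ followed by averaging over $N_0$. The $M_0$-invariants of $R\Gamma_c(\Fl_{\leqslant a},\mc P)_{N(\Q_p)}$ are
\[
\varinjlim_iR\Gamma_c(t^{-i}Y,\mc P)^{t^{-i}N_0t^iM_0}=\varinjlim_{U_t}R\Gamma_c(Y,\mc P)^{N_0M_0}=\varinjlim_{U_t}R\Gamma_c(Y,\mc P)^{K_p}.
\]
The last equality holds because a large power of $U_t$ makes any given class invariant under $\ov N_0$.

The complex $R\Gamma_c(Y,\mc P)^{K_p}$ is perfect over a finite ring. So it is the direct sum of this colimit and a summand on which $U_t$ is nilpotent. For $k$ large, the double coset $K_pmK_p$ acts by zero on the second summand. On the first it acts as $M_0mM_0$ acts on $J(\Fl_{\leqslant a})^{M_0}$, times the unit $\delta_P^{-1/2}(m)$. The same holds with $\Fl$ in place of $Y$.

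Thus \eqref{eq:equi} gives the desired identity modulo $\ell^r$ for $1_{M_0m_0t^kM_0}$ and all large $k$. Modulo $\ell^r$, the element $t$ acts with finite order on the two complexes of $M_0$-invariants. So the identity holds for $k=0$. Now let $r\to\infty$.
\end{proof}

\subsection{Proof of the compatibility theorem}

\begin{proof}[Proof of Theorem \ref{thm:lg}]
The second equality is Lemma \ref{lem:fixed}. For the first, consider the admissible distribution
\[
\Theta=D\,\Theta_\tau-\Theta_1(z_{\mu,\tau}*-).
\]
It is stable by Lemma \ref{lem:good}. We check the hypothesis of Lemma \ref{lem:vanish}. Let $P=MN$ be standard, and let $g$ be stable cuspidal on $M(\Q_p)$. Put $n=n(\tau)$.

For $\nu$ fixed by $\tau$, let $z'_\nu=p^{n(d_\mu-d_\nu)/2}z_{\nu,\tau}$, an element of the Bernstein center of $M$. Twisting a representation by $\delta_P^{-1/2}$ multiplies the eigenvalue of $z_{\nu,\tau}$ by $p^{n(e^+_\nu-e^-_\nu)/2}$. The Tate twist in Proposition \ref{prop:CT} contributes $p^{ne_\nu^-}$. The product of these two factors is $p^{n(d_\mu-d_\nu)/2}$.

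Put $a=a(\nu)$. Apply Corollary \ref{cor:local} on $\Bun_M$ to $\nu$ and to each $\nu'$ with $a(\nu')=a$, and sum over $\nu'$. By Propositions \ref{prop:CT} and \ref{prop:equi},
\[
D_a\tr\big(\tau\times gf^p\mid J(\Fl^\nu)\big)=\tr\big((z'_\nu*g)f^p\mid J(\Fl_a)\big)=\frac{D_a}D\,(r_P\Theta_1)(z'_\nu*g).
\]
Orbits moved by $\tau$ contribute nothing to its trace. Hence
\[
D\,(r_P\Theta_\tau)(g)=\sum_{\tau\nu=\nu}(r_P\Theta_1)(z'_\nu*g).
\]
Since $V_\mu|_{\wh M}=\bigoplus_\nu V_\nu$, the sum of the $z'_\nu$ is the restriction of $z_{\mu,\tau}$ to parameters of $M$. By compatibility with parabolic induction, $(r_P\Theta)(g)=0$.
\end{proof}

\section{A stable trace formula at ramified primes}

In this section we prove Theorem \ref{thmi:stf}. Call $\sigma\in\Gamma_\Q$ \emph{visible} if one of the following holds:
\begin{itemize}
\item $\sigma$ lies in the Weil group of a place of $\ov\Q$ over $p$;
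\item $\sigma$ has positive degree in the Weil group of a place of $\ov\Q$ lying over a prime outside a finite set, which we enlarge when necessary.
\end{itemize}
The elements of the second kind are dense.

\subsection{Interpolation of stable distributions}

\begin{constr}\label{constr:inner}
Let $\mb H$ be quasi-split over $\Q$, with an anisotropic maximal torus over $\R$. Let $\nu$ be minuscule and nontrivial on each $\Q$-simple factor of $\mb H^{\mr{ad}}$. There is an inner form of $\mb H_\R$ whose Cartan involution is conjugation by $\nu(-1)$. By \cite[Proposition 2.6]{Kot86}, it is the real component of a global inner form $\mb H^\nu$ which is quasi-split at all finite primes other than $w$. The homomorphism $z\mapsto\nu(\bar z/z)$ defines a Shimura datum for $\mb H^\nu$, with label $\nu$.
\end{constr}

\begin{prop}\label{prop:interp}
Let $\mb H$ be quasi-split over $\Q$, with an anisotropic maximal torus over $\R$. Let $\nu$ be a minuscule cocharacter whose Galois orbit satisfies Deligne's condition. Suppose that each $\Q$-simple factor of $\mb H^{\mr{ad}}$ has a geometric factor on which $\nu$ is trivial. Then for every $\xi$ and every $w$-regular $f$, there is a continuous function $t\colon\Gamma_{E_\nu}\to\ov\Q_\ell$ with
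\[
t(\sigma)=S_\xi(z_{\nu,\sigma}*f)\qquad\text{for all visible }\sigma\in\Gamma_{E_\nu}.
\]
\end{prop}

\begin{proof}
Suppose first that $\nu$ is nontrivial on each $\Q$-simple factor. Then the Shimura datum for $\mb H^\nu$ is as in Setup \ref{setup:lg}, since each such factor has a compact real component. Elliptic stable classes transfer to every inner form over $\Q_w$. So there is a stable cuspidal function on $\mb H^\nu(\Q_w)$, supported on very regular elliptic elements, with the same stable orbital integrals as $f_w$. Replace $f_w$ by this function, and let $t(\sigma)$ be the trace of $\sigma\times f$ on cohomology. The claim follows from Theorem \ref{thm:lg} and Lemma \ref{lem:good}.

In general, let $\mb H_c$ be the product of the $\Q$-simple factors of $\mb H^{\mr{ad}}$ on which $\nu$ is trivial. Let $\mb H'$ be the identity component of the kernel of $\mb H\to\mb H_c$. Then $\nu$ factors through $\mb H'$. Apply the compatibilities of Fargues--Scholze parameters to $\mb H'\times\mb H_c^{\mr{sc}}\to\mb H$. They show that the distribution $z_{\nu,\sigma}$ on $\mb H$ is the pushforward of the distribution $z_{\nu,\sigma}$ on $\mb H'$.

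Consequently, the classes contributing to $S_\xi(z_{\nu,\sigma}*f)$ lie over a finite set of stable classes of $\mb H_c(\Q)$, independent of $\sigma$. It suffices to treat the part lying over one of them, say that of $\gamma_c$. Its centralizer $\mb T_c$ is a torus, anisotropic over $\R$. Let $\mb L\subset\mb H$ be the preimage of $\mb T_c$, let $\mb L_c$ be the fiber over $\gamma_c$, and put $\mb Y=\mb H_c/\mb T_c$.

Conjugation by $\mb H_c^{\mr{sc}}$ identifies $\mb Y\times\mb L_c$ with the preimage in $\mb H$ of the conjugacy class of $\gamma_c$. This identification commutes with translation by $\mb H'$. It takes the product of $\mb Y$ with a geometric conjugacy class of $\mb L$ to a geometric conjugacy class of $\mb H$.

Choose a $w$-regular function $f'$ on $\mb L(\A_f)$ with two properties. On $\mb L_c(\A_f)$ it is the integral of $f$ over $\mb Y(\A_f)$. It vanishes over all other points of the discrete subgroup $\mb T_c(\Q)\subset\mb T_c(\A_f)$. The functions $z_{\nu,\sigma}*f$ and $z_{\nu,\sigma}*f'$ are then related in the same way.

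A stable orbital integral is an integral over the points of a geometric conjugacy class. So the part of $S_\xi(z_{\nu,\sigma}*f)$ over $\gamma_c$ is a constant multiple of $S_{\xi|\mb L}(z_{\nu,\sigma}*f')$. The first case applies to $(\mb L,\nu)$.
\end{proof}

\subsection{The endoscopic terms}

\begin{setup}\label{setup:stf}
Let $(\mb G,\mb X)$ be of abelian type. Assume that $\mb G_\R$ has an anisotropic maximal torus, and that each $\Q$-simple factor of $\mb G^{\mr{ad}}$ has a compact real component. For a relevant elliptic datum $\e$, let $\mc N_\e$ be the set of $\mb H$-conjugacy classes of cocharacters in the Weyl orbit of $\mu$.
\end{setup}

\begin{lem}\label{lem:endo}
Let $\e$ be relevant and elliptic.
\begin{enumerate}
\item For $\nu\in\mc N_\e$, the pair $(\mb H,\nu)$ satisfies the hypotheses of Proposition \ref{prop:interp}.
\item There is an $L$-embedding $\eta\colon{}^L\mb H\to{}^L\mb G$.
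\item For each $\nu\in\mc N_\e$ there is a continuous $\ell$-adic character $\chi_\nu$ of $\Gamma_{E_\mu E_\nu}$, such that for all visible $\sigma\in\Gamma_{E_\mu}$,
\[
z^\e_{\mu,\sigma}=\sum_{\nu\in\mc N_\e,\ \sigma\nu=\nu}\nu(s)\,\chi_\nu(\sigma)\,z_{\nu,\sigma}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Galois group permutes the geometric factors of each $\Q$-simple factor of $\mb G^{\mr{ad}}$ transitively, and $\mu$ is trivial on one of them. This gives the last hypothesis.

All simple factors of $\mb H$ are classical. A factor of type $D_m$ with $m\geqslant4$ consists of roots $\pm e_i\pm e_j$ inside a factor of $\mb G$ of type C or D. The Galois action preserves the set of all $\pm e_i$, so these weights give a vector representation. In types C and $D^{\mathbb H}$, the characters are integral and the nonzero conjugates of $\mu$ have all coordinates $\pm\frac12$. There we use the label $\mathbb H$. In type $D^\R$ we use the label $\R$.

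(2) Consider first the induced datum for $\mb G^\flat$. This group is a product of simply connected groups and Weil restrictions of forms of $\SO_{2m}$. For the former, an $L$-embedding exists by \cite[Proposition 1]{Lan}. For the latter, it comes from the block embedding $\mr O_{2a}\times\mr O_{2b}\subset\mr O_{2m}$.

By Remark \ref{rem:flat} below we may assume that $\mb G^{\mr{der}}=\mb G^\flat$. It remains to lift the embedding through the torus $Z(\wh G)^\circ$. This is possible because the second cohomology of the Weil group with values in a complex torus vanishes \cite{Raj}.

(3) We have $V_\mu|_{\wh H}=\bigoplus_\nu V_\nu$, and $s$ acts on $V_\nu$ by $\nu(s)$. The group $\eta(W_{E_\mu})$ permutes the summands. The stabilizer of $V_\nu$ acts on it by $r_\nu\otimes\chi^0_\nu$, for a Hecke character $\chi_\nu^0$ of $E_\mu E_\nu$. The formula thus holds with $\chi_\nu=\chi^0_\nu|\cdot|^{-(d_\mu-d_\nu)/2}$. We must show that this Hecke character is algebraic.

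Let $\lambda$ be the discrete parameter of $\mb H_\R$ with $\lambda(z)=(z/\bar z)^{\rho_H}$ on $\C^\times$. The element $\eta\lambda(j)$ inverts $\wh T$. Hence $\eta\lambda(z)=(z/\bar z)^{\rho_H+a}$ for some $a$, and $\eta\lambda(j)^2$ has component $(2\rho_G)(-1)$ in $\wh G$. Since $j^2=-1$, we get $a\in\rho_G-\rho_H+X_*(\wh T)$.

Therefore $\chi^0_\nu(z)=(z/\bar z)^{\langle a,\nu\rangle}$, with $\langle a,\nu\rangle\equiv(d_\mu-d_\nu)/2\pmod\Z$. So $\chi_\nu$ is algebraic at this archimedean place. For the other archimedean places, replace $\mu$ and $\nu$ by their Galois conjugates.
\end{proof}

\begin{rem}\label{rem:flat}
Parts (2) and (3), and the proof of Theorem \ref{thm:stf}, are to be read as follows when $\mb G^{\mr{der}}\ne\mb G^\flat$. The kernel of $\mb G^\flat\to\mb G^{\mr{der}}$ has a Galois action on which complex conjugation acts by $-1$, as it does on $\pi_1(\mb G)$. So there is a central extension $\mb G'\to\mb G$ by an $\R$-anisotropic torus with $\mb G'^{\mr{der}}=\mb G^\flat$, to which $\mu$ lifts, and the statements are made for $\mb G'$. In other words, \emph{we add the hypothesis $\mb G^{\mr{der}}=\mb G^\flat$ to Setup \ref{setup:stf}}. This is the only case that we use.
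\end{rem}

\begin{thm}\label{thm:stf}
Assume Setup \ref{setup:stf}, with $\mb G^{\mr{der}}=\mb G^\flat$, and let $f$ be $w$-regular. For every $\tau$ in a Weil group of $E_\mu$ at $p$,
\begin{equation}\label{eq:stf}
\tr\big(\tau\times f\mid H^*(\mb G,\mb X,\xi)\big)=\sum_\e\iota(\mb G,\e)\,\ST^{\mb H}\big((z^\e_{\mu,\tau}*f^\e)f^\e_\xi\big).
\end{equation}
\end{thm}

\begin{proof}
Only finitely many $\e$ have a nonzero transfer $f^\e$, and we may take each $f^\e$ to be $w$-regular. Both sides of \eqref{eq:stf} make sense for every visible $\sigma\in\Gamma_{E_\mu}$ in place of $\tau$. The left side is continuous in $\sigma$.

By Remark \ref{rem:infty} and Lemma \ref{lem:endo}, the right side is a finite linear combination of functions
\[
\sigma\mapsto1_{\sigma\nu=\nu}\cdot\chi_\nu(\sigma)\,S_{\xi'}(z_{\nu,\sigma}*f^\e).
\]
By Proposition \ref{prop:interp}, these extend continuously to $\Gamma_{E_\mu}$. The two sides agree at the visible elements of the second kind, by Theorems \ref{thm:LKS} and \ref{thm:FL}. These are dense, so the two sides agree at $\tau$.
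\end{proof}

\section{The Scholze--Shin conjecture and applications to Shimura varieties}

In this final section we deduce the local identity and record its global consequences.

\subsection{The local identity}

\begin{thm}\label{thm:main}
Let $p$ be odd and let $\mc G$ be reductive over $\Z_p$. Suppose that $(G,\mu)$ is of abelian type and that $\e$ is quadratic. Then $f^\e_{\tau,h}=_\st z^\e_{\mu,\tau}*h^\e$ for all $\tau\in W_{E_\mu}$ with $n=n(\tau)\geqslant1$ and all locally constant $h$ on $\mc G(\Z_p)$.
\end{thm}

\begin{lem}\label{lem:reduce}
It suffices to prove Theorem \ref{thm:main} when $G^{\mr{der}}=G^\flat$, $s\in Z(\wh H)^\Gamma$ and $s^2=1$.
\end{lem}

\begin{proof}
By \S\ref{ss:transfers} we may take $s\in Z(\wh H)^\Gamma$. Write $s=s_0a^n$, where $a\in Z(\wh H)^{\Gamma,\circ}$ and $s_0$ has image of order at most $2$ in $\wh{G^\flat}$. Let $\e_0$ be the endoscopic datum defined by $s_0$ and the group $Z_{\wh G}(s_0)^\circ\mc H$. Then $\wh H$ is the centralizer of $Z(\wh H)^{\Gamma,\circ}$ in $\wh H_0$. So $H$ is a Levi subgroup of $H_0$.

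Let $\chi$ be the unramified character of $H(\Q_p)$ whose parameter sends geometric Frobenius to $a$. In \eqref{eq:transfer} we have $\langle\beta(\gamma,\delta),a^n\rangle=\chi(\gamma_H)$. By parabolic descent of transfer factors, the constant term from $H_0$ to $H$ sends $h^{\e_0}$ to $h^\e$, and sends $f^{\e_0}_{\tau,h}$ to $\chi^{-1}f^\e_{\tau,h}$. By the definition of the central elements, it sends $z^{\e_0}_{\mu,\tau}*h^{\e_0}$ to $\chi^{-1}(z^\e_{\mu,\tau}*\chi h^\e)$. Finally $\chi h^\e=_\st h^\e$, because $h$ is supported on compact elements. So \eqref{SS} for $\e_0$ implies \eqref{SS} for $\e$, and we may assume $s=s_0$.

Next let $G'\to G$ be a central extension by an unramified induced torus. The members of $\Omega$ lift to $G'$, and $\mu$ has a lift with the same field of definition. Let $h'$ be the pullback of $h$ to $\mc G'(\Z_p)$. The deformation spaces for $\mc G'$ and $\mc G$ coincide, and the level tower for $\mc G$ is the pushout of the one for $\mc G'$; see \cite[\S\S2.5, 3.1]{You}. So $\phi_{\tau,h'}$ is the pullback of $\phi_{\tau,h}$ to the double coset of the lift of $\mu$. Transfers for $G$ are obtained from those for $G'$ by averaging over the central torus \cite[\S5.1]{You}, and averaging commutes with the Bernstein center. So \eqref{SS} for $G'$ implies \eqref{SS} for $G$.

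The usual construction of $z$-extensions gives such a $G'$ with derived group $G^\flat$. So assume $G^{\mr{der}}=G^\flat$. Then $z=s^2$ is a $\Gamma$-invariant element of $Z(\wh G)^\circ$. After changing $s$ by an element of $Z(\wh G)^{\Gamma,\circ}$, we may assume that $z$ has finite order. Let $\epsilon\in\C^\times$ have the same order. The group $(\wh G\times\C^\times)/\langle(z,\epsilon^{-1})\rangle$ is dual to a central extension of $G$ by $\mathbb G_m$ with the same derived group. In it, $s\epsilon^{-1/2}$ has square $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We make the assumptions of Lemma \ref{lem:reduce} and write $\Omega=\{\mu_1,\dots,\mu_k\}$.

\head{Step 1: globalization.} Let $Q$ be the finite group through which $\Gamma_{\Q_p}$ acts on the based root data of $G$ and $H$ together. The image of inertia embeds in $\pi_0(Z_{\wh G}(s))$, which is killed by $2$ because $s^2=1$. As $p$ is odd, this image is tame, so it has order at most $2$. Hence $Q$ is abelian, and is a quotient of $\Z\times\Z/2$.

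Let $c$ act on both based root data by the opposition involution. It commutes with $Q$. It inverts $Z(\wh H)$, and so it fixes $s$. The two actions of $c$ on $\wh T$ differ by an element of the Weyl group of $\wh G$.

Choose odd primes $w,w'$ distinct from each other and from $p$ and $\ell$. Choose a totally real field $\mb F$ of degree $k+2$ in which $p$, $w$ and $w'$ split completely. Let $v_0,\dots,v_{k+1}$ be its places over $p$. By the Grunwald--Wang theorem there is a homomorphism $\Gamma_{\mb F}\to Q\times\langle c\rangle$ with the following local behavior:
\begin{itemize}
\item it is the given map to $Q$ at $v_0$, and is trivial at the other $v_i$;
\item it sends every complex conjugation to $c$;
\item it is unramified over $w$, with Frobenius $c$;
\item it has image $Q$ at some place over $w'$.
\end{itemize}
The exceptional case of that theorem does not arise, since no place over $2$ is prescribed.

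This homomorphism defines a quasi-split group over $\mb F$ and an elliptic endoscopic datum for it. Restrict scalars to $\Q$, and call the results $\mb G^*$ and $\e$, with endoscopic group $\mb H$. Both groups have anisotropic maximal tori over $\R$ and over $\Q_w$.

A place of $\ov\Q$ over $p$ identifies the embeddings of $\mb F$ with the places $v_i$. Put $\boldsymbol\mu=(\mu,\mu_1,\dots,\mu_k,0)$. Its Galois orbit satisfies Deligne's condition. Let $(\mb G,\mb X)$ be the Shimura datum that Construction \ref{constr:inner} attaches to $(\mb G^*,\boldsymbol\mu)$. It satisfies the hypotheses of Theorem \ref{thm:stf}, and $\e$ is relevant. The group $\mb G_{\Q_p}$ is the product of $G$ with $k+1$ split groups, and $\tau$ fixes $\boldsymbol\mu$.

\head{Step 2: comparison.} Let $\mb h$ be the product of $h$ with the unit elements at $v_1,\dots,v_{k+1}$. For each relevant elliptic datum $\e'$ put
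\[
\mb d^{\e'}=f^{\e'}_{\tau,\mb h}-z^{\e'}_{\boldsymbol\mu,\tau}*\mb h^{\e'}.
\]
Take $\xi$ trivial and subtract Theorem \ref{thm:stf} from Theorem \ref{thm:LKS}. For every $w$-regular $f^p$ we obtain
\begin{equation}\label{eq:diff}
\sum_{\e'}\iota(\mb G,\e')\,\ST^{\mb H'}\big(\mb d^{\e'}f^{p,\e'}f^{\e'}_\xi\big)=0 .
\end{equation}

\head{Step 3: isolating one term.} Let $\gamma_H\in\mb H(\Q)$ be elliptic at $w$ and $\infty$, and suppose that the matching stable class $\gamma$ of $\mb G^*$ is very regular. Let $T$ be its centralizer, and let $\kappa\in\mathfrak K(T/\Q)$ be the element defined by $s$. The class $\gamma$ transfers to $\mb G$ at every place.

Choose $f^{p,w}$ so that $\SO_{\gamma_H}(f^{p,w,\e})\ne0$. Choose $f_w$ supported near the stable class of $\gamma$, so that its $\kappa'$-orbital integral at $\gamma$ is nonzero exactly for $\kappa'=\kappa$. Only finitely many rational stable classes meet the supports in \eqref{eq:diff}. By shrinking the support of $f_w$ we exclude all of them except $\gamma$.

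Isomorphism classes of pairs $(\e',\gamma_{H'})$ above $\gamma$ correspond to elements of $\mathfrak K(T/\Q)$ \cite[Lemma 9.7]{Kot86}. This group injects into $\mathfrak K(T/\Q_w)$, since $T$ is elliptic at $w$. So only the pairs isomorphic to $(\e,\gamma_H)$ contribute to \eqref{eq:diff}.

Their contributions are equal. Indeed, transfers and Fargues--Scholze parameters are natural under isomorphisms and under changes of $\eta$. Replacing $s$ by $sz$, with $z$ central, multiplies the factors at $p$ and $\infty$ by $\boldsymbol\mu(z)$ and $\boldsymbol\mu(z)^{-1}$ respectively. The factors away from $p$ are nonzero, by construction and by Remark \ref{rem:infty}. Hence $\SO_{\gamma_H}(\mb d^\e)=0$.

\head{Step 4: conclusion.} In the splitting field of $\mb H$ over $\mb F$, every decomposition group at a place over $p$, $w$ or $\infty$ also occurs at some other place: it is either cyclic or equal to $Q$. So $\mb H$ satisfies weak approximation at $\{p,w,\infty\}$ \cite[\S\S3, 8]{San}. The elements $\gamma_H$ of Step 3 are therefore dense in $\mb H(\Q_p)$, and $\mb d^\e=_\st0$.

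Deformation spaces are compatible with products. By Theorem \ref{thm:FL} at $v_1,\dots,v_{k+1}$,
\[
\mb d^\e=_\st\big(f^\e_{\tau,h}-z^\e_{\mu,\tau}*h^\e\big)\otimes g_1\otimes\dots\otimes g_{k+1}.
\]
Up to a character twist, $g_i$ is a spherical function on a split group. Its Satake transform is a nonzero multiple of $x\mapsto\tr r_{\mu_i}(sx^n)$, where $\mu_{k+1}=0$. This function is not zero, so $g_i$ is not unstable. Hence the first factor is unstable, which is \eqref{SS}.
\end{proof}

\subsection{Applications to Shimura varieties}

\begin{setup}\label{setup:app}
Let $(\mb G,\mb X)$ be of abelian type with $\mb G=\mb G^c$. Let $p$ be an odd prime at which $\mb G$ has a reductive model $\mc G$, and put $K_0=\mc G(\Z_p)$. Let $E$ be a completion of the reflex field over $p$, with residue field of order $q$, inertia group $I_E$ and geometric Frobenius $\Phi$.
\end{setup}

\begin{cor}\label{cor:formula}
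Let $h$ be a function on $K_0$, and let $f^p$ be arbitrary. If $\tau\in W_E$ has large degree in terms of $f^p$, then
\[
\tr\big(\tau\times hf^p\mid H^*(\mb G,\mb X,\xi)\big)=\sum_\e\iota(\mb G,\e)\,\ST^{\mb H}\big((z^\e_{\mu,\tau}*h^\e)f^{p,\e}f^\e_\xi\big).
\]
If $\mb G^{\mr{ad}}$ is anisotropic, this holds for all $\tau$ of positive degree.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:LKS}, Lemma \ref{lem:examples}(1) and Theorem \ref{thm:main}.
\end{proof}

For an irreducible representation $\pi_p$, put $R_{\pi_p}=(r_\mu\circ\varphi_{\pi_p}|_{W_E})^{\mr{ss}}\otimes|\cdot|^{-d_\mu/2}$. Let $a_\xi(\pi_f)$ be the weighted automorphic multiplicity of \cite[\S5.4]{You}.

\begin{cor}\label{cor:zeta}
Suppose that $\mb G^{\mr{ad}}$ is anisotropic and that $\mb G$ has no endoscopy in the sense of \cite[Theorem 6.3.2]{Hai}. Then, as virtual representations of $\mb G(\A_f^p)\times K_0\times W_E$,
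\[
H^*(\mb G,\mb X,\xi)^{\mr{ss}}=\sum_{\pi_f}a_\xi(\pi_f)\,\big[\pi^p\boxtimes\pi_p|_{K_0}\boxtimes R_{\pi_p}\big].
\]
For every neat level $K=K_pK^p$ with $K_p\subset K_0$, the semisimple local zeta factor at $E$ is
\[
\prod_{\pi_f}\det\big(1-q^{-s}\Phi\mid R_{\pi_p}^{I_E}\big)^{-a_\xi(\pi_f)\dim\pi_f^K}.
\]
\end{cor}

\begin{proof}
In \cite[\S5.4.1]{You} these statements are deduced from the stabilized trace formula and the principal case of \eqref{SS}. The former is Theorem \ref{thm:LKS}, and the latter is a case of Theorem \ref{thm:main}.
\end{proof}

\end{document}
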